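\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\one}{\mathbf{1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}

\title[Locality in the random-cluster model]{Locality of the critical parameter in the random-cluster model with $1<q<2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every cluster weight $1<q<2$, we show that the critical parameter of the random-cluster model is continuous under local convergence of infinite transitive graphs that are not one-dimensional. This settles a conjecture of Duminil-Copin and Tassion for these values of $q$. It follows from a finite-size criterion for percolation whose constants depend on the graph only through its degree. The same estimates exclude percolation at criticality on every transitive graph of more than quadratic growth.
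\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The random-cluster model was introduced by Fortuin and Kasteleyn \cite{FK} as a common framework for percolation and the Ising and Potts models. It is a random subgraph of a graph $G$, governed by an edge parameter $p\in[0,1]$ and a cluster weight $q>0$. The value $q=1$ gives Bernoulli percolation, and $q=2$ corresponds to the Ising model. For $q\ge1$, an infinite cluster appears when $p$ passes a critical value $p_c(G)$.

For $q=1$, Schramm conjectured that $p_c$ is local: two transitive graphs that agree on a large ball have close critical values, as long as these values stay away from $1$ \cite{BNP}. This was proved for abelian Cayley graphs in \cite{MT}, for graphs of uniform exponential growth in \cite{Hut} and for graphs of polynomial growth in \cite{CMT}. Easo and Hutchcroft \cite{EH} proved it in general; see \cite{TN} for site percolation. Duminil-Copin and Tassion \cite[Conjecture 1]{DT} extended the conjecture to the random-cluster model. Using the infrared bound, they verified it for integer $q\ge2$ along the sequence $\mathbb{Z}^k\times(\mathbb{Z}/2n\mathbb{Z})^{l}$ with $k\ge3$. Bodineau's slab theorem \cite{Bod} is a related result for $q=2$.

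Here we prove the conjecture of \cite{DT} for all $q\in(1,2)$ and all transitive graphs that are not one-dimensional. No other assumption on growth, amenability or unimodularity is made.

The plan comes from the work of Cai, Procaccia and Zhang \cite{CPZ} on finitary random interlacements, which builds on \cite{DGRS}. They obtain continuity of a critical parameter from finite-size criteria on its two sides. To reach these criteria they send a cutoff to infinity and pay for each increase of the cutoff with a summable increase of the intensity. The payment is justified by a bridging lemma, which turns a pivotal event at the scale of the cutoff into pivotal edges, under an a priori connectivity assumption \cite[Section 6.2]{CPZ}. Their cutoff is the length of a trajectory. Ours is the number of vertices from which a cluster counts as large.

Our bridging lemmas rest on a separation inequality from a recent preprint of Wu and Yang \cite{WY}, which we quote as Proposition \ref{sep}. They use it to show that there is no percolation at $p_c$ on $\mathbb{Z}^k$ for $k\ge3$ and $1<q<2$. We also borrow two steps of their argument, a halving procedure and a second moment count, which they adapt from earlier work on $q=1$. That argument needs volume growth faster than quadratic, and it exchanges the roles of two vertices by translation invariance. The first requirement already fails for the approximation of $\mathbb{Z}^3$ by $\mathbb{Z}^2\times(\mathbb{Z}/n\mathbb{Z})$. We remove it by sprinkling as in \cite{CPZ}. The second has no substitute on nonunimodular graphs, and for these we give a different proof.

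The values $q<1$ and $q\ge2$ are not treated. Proposition \ref{sep} cannot hold with any positive exponent when $q>2$, since it forces the free and wired critical values to agree, and on regular trees they do not \cite{Hag}. It would be interesting to decide whether there is percolation at criticality on graphs of quadratic growth. They are covered by our locality theorem, but not by Corollary \ref{critical}.

\subsection{Notations and Preliminaries}\label{notations}
A number $q\in(1,2)$ is fixed throughout and omitted from the notation.

\medskip
\textbf{Graphs:} Let $\cG_d$ be the set of infinite, connected, simple, vertex-transitive graphs $G=(V,E)$ of degree $d<\infty$, each with a root $o$. We write $B_x(r)$ for the ball of radius $r$ around $x$, and also for the subgraph that it induces. The sphere is $\partial B_x(r)$, and $B(r):=B_o(r)$. A sequence $G_n$ \emph{converges locally} to $G$ if, for each $r$, the rooted balls $B(r)$ of $G_n$ and $G$ are isomorphic for all large $n$.

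A graph is \emph{one-dimensional} if $|B(r)|=O(r)$. We denote by $\cG_d^*$ the set of graphs in $\cG_d$ that are not one-dimensional.

\medskip
\textbf{Unimodularity:} Let $\Gamma$ be the automorphism group of $G$ and let $\Gamma_x$ be the stabilizer of $x$. The graph is \emph{unimodular} if $|\Gamma_xy|=|\Gamma_yx|$ for all neighbors $x,y$. In this case the mass-transport principle holds \cite[Section 8.2]{LP}: if $F:V^2\to[0,\infty]$ is invariant under the diagonal action of $\Gamma$, then
\begin{equation}\label{mtp}
\sum_{x\in V}F(o,x)=\sum_{x\in V}F(x,o).
\end{equation}

\medskip
\textbf{The model on a finite graph:} On a finite graph with edge parameters $p_e\in[0,1]$, the random-cluster measure is
\[
P[\omega]\propto q^{k(\omega)}\prod_e p_e^{\omega_e}(1-p_e)^{1-\omega_e},
\]
where $\omega_e=1$ if $e$ is open, $\omega_e=0$ otherwise, and $k(\omega)$ is the number of open clusters. Loops and multiple edges are allowed. To \emph{wire} a set of vertices is to identify its elements. The cluster of $x$ is denoted by $C_x$. We use the following standard properties \cite[Chapter 3]{Gri}.
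\begin{enumerate}
\item[(P1)] The conditional probability $r_e$ that $e$ is open, given all other edges, is an increasing function of those edges and lies in $[p_e/2,p_e]$.
\item[(P2)] Increasing functions are positively correlated (FKG inequality).
\item[(P3)] The measure increases stochastically when a parameter is raised, an edge is added or a set is wired. Conditioning an edge to be open or closed amounts to setting its parameter to $1$ or $0$.
\end{enumerate}
Let $\omega^F$ be obtained from $\omega$ by opening the edges of a set $F$. If these edges have parameters at least $\epsilon$, then (P1) gives, for every event $A$,
\begin{equation}\label{insert}
P[\omega^F\in A]\le(2/\epsilon)^{|F|}P[A].
\end{equation}
An edge is \emph{pivotal} for $A$ if changing its state changes whether $A$ occurs.

\medskip
\textbf{The separation inequality:} Give the vertices of a finite graph nonnegative weights and fix a threshold $n>0$. A cluster is \emph{large} if its total weight is at least $n$. For sets of vertices $U,W,S$, which may overlap, define
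\begin{align*}
D(U,W)&:=\{\text{there are large clusters $X\ne Y$ with $X\cap U\ne\emptyset$, $Y\cap W\ne\emptyset$}\},\\
\cV(S)&:=\{\text{no large cluster meets $S$}\}.
\end{align*}
For an edge $e=xy$ we write $D(e):=D(\{x\},\{y\})$.

\begin{proposition}[{Wu and Yang \cite[Theorem 1.2 and Lemma 2.1]{WY}}]\label{sep}
Let $\alpha:=((2-q)/500)^2$ and let $P$ be a random-cluster measure on a finite graph with arbitrary edge parameters. For all vertex weights, all thresholds and all sets $U,W,S$,
\begin{equation}\label{sep1}
P[D(U,W)\cap\cV(S)]\le P[D(U,W)]\,P[\cV(S)]^{\alpha}.
\end{equation}
Moreover, if $P^T$ is the measure in which a set $T$ is wired, then
\begin{equation}\label{sep2}
P[S\nlr T]\le P^T[S\nlr T]^{\alpha}.
\end{equation}
\end{proposition}

\medskip
\textbf{Critical values:} For $G\in\cG_d$, let $\phi^0_{L,p}$ be the measure on $B(L)$ with all parameters equal to $p$, and let $\phi^1_{L,p}$ be the same measure with $\partial B(L)$ wired. As $L\to\infty$, the measures $\phi^0_{L,p}$ increase to the \emph{free measure} $\phi_p$ on $G$. It is $\Gamma$-invariant, tail trivial and stochastically increasing in $p$; see \cite[Chapter 4]{Gri} and \cite{HJL}. The numbers
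\[
w_L(G,p):=\phi^1_{L,p}[o\lr\partial B(L)]
\]
are nonincreasing in $L$. The free and wired percolation probabilities are
\[
\theta^0(G,p):=\phi_p[|C_o|=\infty],\qquad \theta^1(G,p):=\lim_{L\to\infty}w_L(G,p).
\]
By (P3), \eqref{sep2} and the inequality $1-(1-x)^\alpha\ge\alpha x$,
\[
w_L\ge\phi_p[o\lr\partial B(L)]\ge\phi^0_{L,p}[o\lr\partial B(L)]\ge\alpha w_L .
\]
Hence, as observed in \cite{WY} for the cubic lattice,
\begin{equation}\label{freewired}
\alpha\theta^1\le\theta^0\le\theta^1 .
\end{equation}
The two boundary conditions therefore have the same critical value,
\[
p_c(G):=\inf\{p:\theta^0(G,p)>0\}=\inf\{p:\theta^1(G,p)>0\}.
\]
By (P1), $\phi_p$ lies between Bernoulli percolations of parameters $p/2$ and $p$. In particular $p_c(G)>0$. A one-dimensional graph has infinitely many disjoint cutsets of bounded size, so its critical value is $1$.

\section{Statements of Results}

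The first theorem is the locality of the critical parameter.

\begin{theorem}\label{locality}
Let $1<q<2$. Let $G_n$ be infinite, connected, locally finite transitive graphs that are not one-dimensional, and suppose that they converge locally to a transitive graph $G$. Then
\[
\lim_{n\to\infty}p_c(G_n)=p_c(G).
\]
\end{theorem}

In particular, the conclusion holds whenever $p_c(G_n)<1$ for all $n$. One-dimensional graphs must be excluded, because $\mathbb{Z}\times(\mathbb{Z}/n\mathbb{Z})$ converges to $\mathbb{Z}^2$.

Theorem \ref{locality} is deduced from a finite-size criterion. For integers $R\ge0$ and $n\ge1$, define
\[
\psi_R(p,n):=\phi_p\big[B(R)\text{ meets a cluster with at least $n$ vertices}\big].
\]

\begin{theorem}\label{criterion}
Let $1<q<2$ and $d\ge3$. There is $\delta=\delta(q,d)>0$ such that, for every integer $R\ge0$ and every $\epsilon\in(0,1/3)$, there is an integer $N=N(q,d,R,\epsilon)$ with the following property. For all $G\in\cG_d^*$ and $p\in[\epsilon,1-2\epsilon]$,
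\[
\psi_R(p,N)\ge1-\delta\quad\Longrightarrow\quad p_c(G)\le p+\epsilon .
\]
\end{theorem}

If the growth of $G$ is more than quadratic, the loss of $\epsilon$ can be avoided. This gives the following.

\begin{corollary}\label{critical}
Let $1<q<2$, and let $G\in\cG_d$ be such that $|B(r)|$ is not $O(r^2)$. Then $\theta^0(G,p_c(G))=\theta^1(G,p_c(G))=0$.
\end{corollary}

For $G=\mathbb{Z}^k$ with $k\ge3$ this is the main theorem of \cite{WY}. For the free measure on nonamenable unimodular graphs see \cite{HJL}. For $q=1$, absence of percolation at criticality on all quasi-transitive graphs with $p_c<1$ is proved in \cite{OAI}.

When the limit graph is a tree, the limit in Theorem \ref{locality} is explicit.

\begin{corollary}\label{girth}
Let $1<q<2$ and $d\ge3$. If the girth of $G_n\in\cG_d^*$ tends to infinity, then $p_c(G_n)\to q/(d+q-2)$.
\end{corollary}

\section{Proof of Theorem \ref{locality}}\label{prooflocality}

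We take Theorem \ref{criterion} for granted in this section. After discarding finitely many terms, all the graphs have the same degree $d$. We have $d\ge3$, since the only graph in $\cG_2$ is the line. There are two inequalities to prove:
\begin{enumerate}
\item $\limsup_n p_c(G_n)\le p_c(G)$;
\item $\liminf_n p_c(G_n)\ge p_c(G)$.
\end{enumerate}
The second is a known consequence of the mean-field bound of Duminil-Copin, Raoufi and Tassion \cite{DRT}; see \cite[Section 2]{DT}. We recall the derivation, since we need a constant that is uniform in the graph.

\begin{lemma}\label{meanfield}
If $G\in\cG_d$ and $p_c(G)<p<1$, then $\theta^1(G,p)\ge\frac12(1-p)^d(p-p_c(G))$.
\end{lemma}

\begin{proof}
Let $\mu=\phi^1_{2n,t}$, $A=\{o\lr\partial B(n)\}$, $\theta_n(t)=\mu[A]$ and $\theta_0=1$. Lemma 3.2 of \cite{DRT}, which is valid for every monotonic measure on the edges of a finite graph, states that
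\[
\sum_e\Cov_\mu(\one_A,\omega_e)\ge\frac{n\,\mu[A](1-\mu[A])}{4\max_{x\in B(n)}\sum_{k=0}^{n-1}\mu[x\lr\partial B_x(k)]}.
\]
For $x\in B(n)$ and $k\le n/2$ we have $B_x(2k)\subset B(2n)$, so $\mu[x\lr\partial B_x(k)]\le\theta_k$ by (P3). These probabilities are nonincreasing in $k$, so the sum in the denominator is at most $2\sum_{k<n}\theta_k$. The left side equals $t(1-t)\theta_n'(t)$, which is at most $\theta_n'(t)/4$. Also $1-\theta_n(t)\ge(1-p)^d$ for $t\le p$. Thus
\[
\theta_n'(t)\ge\frac{(1-p)^d}{2}\cdot\frac{n\,\theta_n(t)}{\sum_{k<n}\theta_k(t)},\qquad 0<t\le p.
\]
Since $w_{2n}\le\theta_n\le w_n$, we have $\theta_n(t)\to\theta^1(G,t)$. For $t>p_c(G)$ this limit is positive, so the last fraction tends to $1$. Integrate over $(p_c(G),p)$ and apply Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{locality}]
For (1): We may assume $p_c(G)<1$. Take $p\in(p_c(G),1)$ and $\epsilon\in(0,1/3)$ with $p\in[\epsilon,1-2\epsilon]$. By tail triviality, $\phi_p$-almost surely there is an infinite cluster in $G$. Choose $R$ such that $B(R)$ meets an infinite cluster with probability greater than $1-\delta$, and let $N$ be given by Theorem \ref{criterion}. The event defining $\psi_R(p,N)$ is increasing and depends only on the edges of $B(R+N)$. Hence there is $L\ge R+N$ such that
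\begin{equation}\label{localcondition}
\phi^0_{L,p}\big[B(R)\text{ meets a cluster with at least $N$ vertices}\big]>1-\delta .
\end{equation}
This condition involves only the rooted ball $B(L)$, so it holds in $G_n$ for all large $n$. By (P3) we then have $\psi_R(p,N)>1-\delta$ in $G_n$, and Theorem \ref{criterion} gives $p_c(G_n)\le p+\epsilon$. Let $\epsilon\downarrow0$ and then $p\downarrow p_c(G)$.

For (2): Take $p<p_c(G)$ and $L\ge1$. For all large $n$, Lemma \ref{meanfield} gives
\[
w_L(G,p)=w_L(G_n,p)\ge\theta^1(G_n,p)\ge\tfrac12(1-p)^d\big(p-p_c(G_n)\big),
\]
where the last inequality is trivial if $p\le p_c(G_n)$. Since $w_L(G,p)\to0$ as $L\to\infty$, we obtain $\liminf_np_c(G_n)\ge p$.
\end{proof}

\section{Proof outline of Theorem \ref{criterion}}\label{outline}

From now on we fix $d$, $R$ and $\epsilon$, and set
\begin{equation}\label{delta}
\gamma:=\min\Big\{1-2^{-1/12},\frac1{2d}\Big\},\qquad \delta:=\frac13\gamma^{1/\alpha}.
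\end{equation}
We write $K_x:=B_x(R)$ and $\psi:=\psi_R$. Unless we say otherwise, constants $C,C_1,C_2,N_1,N_2$ depend only on $(q,d,R,\epsilon)$. The value of $C$ may change from line to line.

We split the proof into four sub-questions, the first two of which are geometric.
\begin{enumerate}
\item[\textbf{SQ1}:] If $G\in\cG_d^*$, then $|B(r)|\ge\frac14r^{5/4}$ for all integers $r\ge1$.
\item[\textbf{SQ2}:] If $G\in\cG_d$ is nonunimodular, there are a set $\cO$ of oriented edges and integers $1\le b<a\le d$ such that every vertex is the tail of $a$ elements of $\cO$ and the head of $b$ elements of $\cO$.
\item[\textbf{SQ3}:] There is $N_1$ such that, if $G\in\cG_d^*$ is unimodular, $p\in[\epsilon,1-2\epsilon]$ and $\psi(p,N_1)\ge1-\delta$, then $p_c(G)\le p+\epsilon$.
\item[\textbf{SQ4}:] There is $N_2$ such that, if $G\in\cG_d$ is nonunimodular, $p\in[\epsilon,1-2\epsilon]$ and $\psi(p,N_2)\ge1-\delta$, then $\theta^1(G,p)>0$.
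\end{enumerate}
As $\psi(p,n)$ is nonincreasing in $n$, Theorem \ref{criterion} follows with $N=\max\{N_1,N_2\}$.

For \textbf{SQ3} we compare $\psi(p,2n)$ with $\psi(p,n)$. A sizable difference between them forces a ball of volume much larger than $n$ to meet distinct clusters with at least $n$ vertices. While $\psi(p,n)$ is close to $1$, the bridging lemma brings two such clusters from distance $r$ to the two ends of an edge, at a cost $Cr^{13/12}$. The probability of the resulting event is controlled by a derivative in $p$, and its integral over the subcritical phase is $O(1/n)$. After a small increase of $p$ we therefore only need a radius $r$ with $r^{13/12}\ll n\ll|B(r)|$, and \textbf{SQ1} provides one. This is carried out in Section \ref{SQ3}.

The bound $O(1/n)$ relies on \eqref{mtp}. For \textbf{SQ4} we instead join every vertex to a ghost, and then switch the new edges off continuously. As long as every ball $K_x$ is likely to reach the ghost, bridging and \textbf{SQ2} show that a cluster which misses the ghost has, in expectation, a number of pivotal edges proportional to its volume. A martingale estimate bounds this number by a smaller power of the volume. Such clusters must then be small, and this improves the assumption we started from. The details are in Section \ref{SQ4}.

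The two geometric statements have short proofs.

\begin{proof}[Proof of \textbf{SQ1}]
By transitivity and compactness, $G$ contains a bi-infinite geodesic $(x_i)_{i\in\mathbb{Z}}$. If every vertex were within a fixed distance $s$ of it, we would have $|B(r)|\le(2r+2s+1)|B(s)|$, and $G$ would be one-dimensional. So for each $r\ge0$ there is a vertex $z$ at distance exactly $2r+1$ from the geodesic. Shift the indices so that $\dist(z,x_0)=2r+1$. The balls of radius $r$ around $z$, $x_0$, $x_{2r+1}$ and $x_{-2r-1}$ are disjoint and lie in $B_{x_0}(3r+1)$. Hence $|B(3r+1)|\ge4|B(r)|$, and by induction $|B((3^k-1)/2)|\ge4^k$.

Given $r\ge1$, choose $k$ with $3^k\le2r+1<3^{k+1}$. Since $3^{5/4}<4$, we get $|B(r)|\ge4^k\ge\frac14(3^{k+1})^{5/4}\ge\frac14r^{5/4}$.
\end{proof}

\begin{proof}[Proof of \textbf{SQ2}]
There are neighbors $x,y$ with $a:=|\Gamma_xy|>b:=|\Gamma_yx|$. Let $\cO$ be the $\Gamma$-orbit of $(x,y)$. Exactly $a$ of its elements have tail $x$, and exactly $b$ have head $y$. By transitivity the same counts hold at every vertex.
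\end{proof}

\section{Proof of SQ3}\label{SQ3}

\subsection{Bridging Lemmas}

The first lemma allows arbitrary vertex weights, because it is used again in Section \ref{SQ4}. Part (a) is the form in which \eqref{sep1} is applied in \cite[(1.3)]{WY}.

\begin{lemma}\label{basic}
Let $P$ be a random-cluster measure on a finite graph, with any vertex weights and any threshold.
\begin{enumerate}
\item[(a)] If $P[\cV(S)]\le3\delta$, then for all sets $U,W$,
\[
(1-\gamma)P[D(U,W)]\le P[D(U,S)]+P[D(S,W)].
\]
\item[(b)] If $(U,F)$ is a connected subgraph whose edges have parameters at least $\epsilon$, then
\[
P[D(U,U)]\le(2/\epsilon)^{|F|}\sum_{e\in F}P[D(e)].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{sep1} and \eqref{delta}, the event $D(U,W)\setminus\cV(S)$ has probability at least $(1-\gamma)P[D(U,W)]$. On this event, let $X,Y$ be as in the definition of $D(U,W)$, and let $Z$ be a large cluster meeting $S$. If $Z\ne X$ then $D(U,S)$ occurs. If $Z=X$ then $D(S,W)$ occurs.

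(b) List the edges of $F$ as $e_1,\dots,e_m$ and let $F_j=\{e_1,\dots,e_j\}$. If $\omega\in D(U,U)$, then at least two large clusters meet $U$ in $\omega$, and only one does in $\omega^F$. Opening an edge can lower this number only by joining two distinct large clusters. Hence $\omega^{F_{j-1}}\in D(e_j)$ for some $j$. Apply \eqref{insert} and sum over $j$.
\end{proof}

In the rest of this section we work under $\phi_p$ with $p<p_c(G)$. All vertices have weight one, and $D_n$ and $\cV_n$ denote the events with threshold $n$. Lemma \ref{basic} remains valid for $\phi_p$ and finite sets. Indeed, the indicators of the events involved are locally constant at every configuration whose clusters are all finite. Such configurations have full measure, so the probabilities under $\phi^0_{L,p}$ converge to those under $\phi_p$. Define
\[
\Delta_n(p):=\sum_{e\ni o}\phi_p[D_n(e)].
\]
The next lemma is the halving procedure of \cite[Section 4]{WY}, run along a geodesic.

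\begin{lemma}\label{bridge}
Let $G\in\cG_d$, $\epsilon\le p<p_c(G)$ and $\psi(p,n)\ge1-2\delta$. If $r\ge1$ and $\dist(x,y)\le r$, then
\[
\phi_p[D_n(K_x,K_y)]\le Cr^{13/12}\Delta_n(p).
\]
\end{lemma}

\begin{proof}
Let $m_j$ be the supremum of the left side over all pairs with $\dist(x,y)\le2^j$. If $\dist(x,y)\le1$, then $K_x$ and $K_y$ both lie in $B_x(R+1)$. Lemma \ref{basic}(b) for this ball, together with transitivity, gives $m_0\le C\Delta_n(p)$.

If $\dist(x,y)\le2^{j+1}$, choose $z$ within distance $2^j$ of both $x$ and $y$. We have $\phi_p[\cV_n(K_z)]=1-\psi(p,n)\le2\delta$, so Lemma \ref{basic}(a) applies with $S=K_z$. It gives
\[
m_{j+1}\le\frac{2}{1-\gamma}\,m_j\le2^{13/12}m_j .
\]
Iterate up to the first $j$ with $2^j\ge r$.
\end{proof}

\subsection{Two Large Clusters at an Edge}

Part (a) of the following lemma is an estimate of the type introduced in \cite{AKN} and extended to unimodular graphs, for $q=1$, in \cite{Hut}. On the cubic lattice it follows from \cite[Lemma 3.1]{WY}. We need it only for Corollary \ref{critical}. Part (b) shows what is gained by allowing $p$ to move.

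\begin{lemma}\label{twoclusters}
Let $G\in\cG_d$ be unimodular and let $n\ge1$.
\begin{enumerate}
\item[(a)] If $p\in[\epsilon,1-\epsilon]$ and $p<p_c(G)$, then $\Delta_n(p)\le Cn^{-1/2}$.
\item[(b)] If $0<p<p+s<p_c(G)$, there is $p'\in[p,p+s]$ with $\Delta_n(p')\le4/(ns)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k\ge1$ let $A_k=\{|C_o|>k\}$ and $I_k(p)=\sum_e\phi_p[e\text{ is pivotal for }A_k]$. The event $A_k$ is increasing and depends only on the edges of $B(k)$. It is decided by exploring $C_o$ until $k+1$ vertices have been found or the cluster is exhausted, which reveals at most $dk$ edges. Apply Lemma \ref{pivotal} to $\phi^0_{L,p}$ and let $L\to\infty$. With bounded convergence for the integral, this gives
\begin{equation}\label{Ik}
\int_0^1I_k(p)\,dp\le2,\qquad I_k(p)\le\frac{2\sqrt{dk}}{p(1-p)} .
\end{equation}
We claim that for $p<p_c(G)$,
\begin{equation}\label{DeltaI}
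\Delta_n(p)\le2\sum_{k\ge n}\frac{I_k(p)}{k(k+1)} .
\end{equation}
Part (a) then follows from the second bound in \eqref{Ik}. By the first bound, the right side of \eqref{DeltaI} has integral at most $4/n$ over $[p,p+s]$, which gives (b).

To prove the claim, recall that all clusters are finite, and set
\[
F(v,x):=\phi_p\Big[\one_{x\in C_v}\sum_{y\sim x}\one_{D_n(xy)}\Big(\frac1{|C_x|}-\frac1{|C_x|+|C_y|}\Big)\Big].
\]
Suppose that $x\in C_o$ and that $D_n(xy)$ occurs. Then the edge $xy$ is pivotal for $A_k$ whenever $|C_x|\le k<|C_x|+|C_y|$. All these $k$ are at least $n$, and the sum of $1/(k(k+1))$ over them is the difference in the definition of $F$. Only one endpoint of $xy$ lies in $C_o$, so no edge is counted twice. Therefore
\[
\sum_xF(o,x)\le\sum_{k\ge n}\frac{I_k(p)}{k(k+1)} .
\]
On the other hand,
\[
\sum_vF(v,o)=\sum_{y\sim o}\phi_p\Big[\one_{D_n(oy)}\frac{|C_y|}{|C_o|+|C_y|}\Big].
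\]
By \eqref{mtp}, the last sum is unchanged if the numerator $|C_y|$ is replaced by $|C_o|$. The two versions add up to $\Delta_n(p)$, so each equals $\Delta_n(p)/2$. A second use of \eqref{mtp}, now for $F$, proves \eqref{DeltaI}.
\end{proof}

\subsection{From Cutoff \texorpdfstring{$n$}{n} to Cutoff \texorpdfstring{$2n$}{2n}}

We first record the second moment count of \cite[(4.3)]{WY} on a general transitive graph.

\begin{lemma}\label{second}
Let $G\in\cG_d$, $\epsilon\le p<p_c(G)$ and $\psi(p,n)\ge1-2\delta$. For every integer $r\ge1$,
\[
\big(\psi(p,n)-\psi(p,2n)\big)^2\le C\Big(\frac{n}{|B(r)|}+r^{13/12}\Delta_n(p)\Big).
\]
\end{lemma}

\begin{proof}
Let $M_x$ be the largest number of vertices in a cluster meeting $K_x$, and let
\[
Z:=\{x\in B(r):n\le M_x<2n\}.
\]
The expectation of $|Z|$ is $|B(r)|(\psi(p,n)-\psi(p,2n))$. For $x\in Z$, choose a cluster $X$ that meets $K_x$ and has $M_x$ vertices. At most $2n|K_o|$ vertices $y$ satisfy $K_y\cap X\ne\emptyset$. For every other $y\in Z$ the event $D_n(K_x,K_y)$ occurs. Hence
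\[
|Z|^2\le2n|K_o|\,|B(r)|+\sum_{x,y\in B(r)}\one_{D_n(K_x,K_y)} .
\]
Take expectations, use Jensen's inequality on the left and Lemma \ref{bridge} with distance $2r$ on the right, and divide by $|B(r)|^2$.
\end{proof}

We can now pay for a doubling of the cutoff with a small increase of $p$. The next proposition plays the role of the inequality between partial derivatives in \cite[Section 6.2]{CPZ}.

\begin{proposition}\label{step}
There is $C_1$ such that the following holds. Let $G\in\cG_d^*$ be unimodular, and suppose that $p\ge\epsilon$, $p+n^{-1/28}<p_c(G)$ and $\psi(p,n)\ge1-2\delta$. Then
\[
\psi(p+n^{-1/28},2n)\ge\psi(p,n)-C_1n^{-1/56}.
\]
\end{proposition}

\begin{proof}
Lemma \ref{twoclusters}(b) gives $p'\in[p,p+n^{-1/28}]$ with $\Delta_n(p')\le4n^{-27/28}$. Let $r=\lceil n^{6/7}\rceil$. By \textbf{SQ1} we have $n/|B(r)|\le4n^{-1/14}$, while
\[
r^{13/12}\Delta_n(p')\le Cn^{13/14}\,n^{-27/28}=Cn^{-1/28}.
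\]
Since $\psi(p',n)\ge\psi(p,n)\ge1-2\delta$, Lemma \ref{second} applies at $p'$. It gives $\psi(p',2n)\ge\psi(p',n)-C_1n^{-1/56}$. The proposition follows because $\psi$ is nondecreasing in its first argument.
\end{proof}

\subsection{Proving SQ3}

Choose $N_1$ so large that the numbers $n_j:=2^jN_1$ satisfy
\[
\sum_{j\ge0}n_j^{-1/28}\le\epsilon,\qquad C_1\sum_{j\ge0}n_j^{-1/56}\le\delta .
\]
Let $G$ and $p$ be as in \textbf{SQ3}, and suppose that $p+\epsilon<p_c(G)$. Put $p_0=p$ and $p_{j+1}=p_j+n_j^{-1/28}$, so that $p_j\le p+\epsilon$ for all $j$. By induction on $j$, Proposition \ref{step} applies at every step and yields
\[
\psi(p_j,n_j)\ge1-\delta-C_1\sum_{i<j}n_i^{-1/56}\ge1-2\delta .
\]
Thus $\psi(p+\epsilon,n_j)\ge1-2\delta$ for all $j$. As $K_o$ is finite, it meets an infinite cluster with $\phi_{p+\epsilon}$-probability at least $1-2\delta>0$. This contradicts $p+\epsilon<p_c(G)$. \qed

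\section{Proof of SQ4}\label{SQ4}

In this section $G\in\cG_d$ is nonunimodular, $p\in[\epsilon,1-2\epsilon]$, and $\cO,a,b$ are given by \textbf{SQ2}.

\subsection{A Ghost Vertex}

Fix $L>R$ and let $\Lambda=B(L-1)$. Form a finite graph $H$ as follows. Delete the edges of $G$ that have no endpoint in $\Lambda$, and identify all vertices outside $\Lambda$ to a single vertex $g$. Let $E_0$ be the set of remaining edges, and give them parameter $p$. Then add an edge $xg$ of parameter $s\in[0,1]$ for each $x\in\Lambda$. Let $P_s$ be the random-cluster measure on $H$, with expectation $\mathbb{E}_s$. Sets of vertices of $G$ are identified with their images in $H$. Define
\[
u(s):=\max_{x\in V}P_s[K_x\nlr g].
\]
The probability is zero unless $K_x\subset\Lambda$. Hence $u$ is the maximum of finitely many continuous functions of $s$, and is continuous. At the two ends of the interval,
\begin{equation}\label{ends}
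u(1)=0,\qquad P_0[o\lr g]=w_L(G,p).
\end{equation}

\subsection{Clusters that Miss the Ghost}

The comparison between the volume of a finite cluster and its pivotal edges in the next proof is in the spirit of the work of Hermon and Hutchcroft \cite{HH} on supercritical Bernoulli percolation.

\begin{proposition}\label{volume}
There is $C_2$, independent of $G$, $p$, $L$ and $s$, with the following property. Suppose that $u(s)\le3\delta$. Let $K=K_z\subset\Lambda$ for some $z$, and let $\cC$ be the union of the clusters in $H$ that meet $K$. Then
\[
\chi:=\mathbb{E}_s\big[|\cC|\,\one_{K\nlr g}\big]\le C_2 .
\]
\end{proposition}

\begin{proof}
Let $A=\{K\lr g\}$ and $I=\sum_{e\in E_0}P_s[e\text{ is pivotal for }A]$. We bound $I$ from below and from above.

\smallskip
\textbf{Step 1:} $\chi\le CI$. Let $H'$ be obtained from $H$ by wiring $K$ into a vertex $v$. Let $P'$ be the random-cluster measure on $H'$ with the same parameters, and $\mathbb{E}'$ its expectation. The two measures are defined on the same edge configurations. Wiring $K$ lowers the number of clusters by an amount between $0$ and $|K|$, so
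\begin{equation}\label{density}
2^{-|K|}P_s\le P'\le2^{|K|}P_s .
\end{equation}
In $H'$, give weight one to $v$ and $g$ and weight zero to all other vertices, and take the threshold to be $1$. The large clusters are those of $v$ and $g$, and they are distinct exactly on $A^c$. For every $x\in V$, the event $\cV(K_x)$ implies that $K_x\nlr g$ in $H$. The latter event is decreasing, so (P3) gives
\begin{equation}\label{hyp}
P'[\cV(K_x)]\le u(s)\le3\delta .
\end{equation}
Define a finitely supported function on $V$ by
\[
f(x):=P'[D(K_x,\{g\})]=P'[A^c,\ K_x\cap\cC\ne\emptyset].
\]
By \eqref{hyp} and Lemma \ref{basic}(a) with $S=K_y$, for every $(x,y)\in\cO$,
\[
(1-\gamma)f(x)\le P'[D(K_x,K_y)]+f(y).
\]
Sum this over $\cO$. Each value of $f$ appears $a$ times on the left and $b$ times on the right. Since $(1-\gamma)a-b\ge1-\gamma d\ge\frac12$, we obtain
\begin{equation}\label{summed}
\frac12\sum_{x\in V}f(x)\le\sum_{(x,y)\in\cO}P'[D(K_x,K_y)].
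\end{equation}

For $(x,y)\in\cO$, the sets $K_x$ and $K_y$ lie in $B_x(R+1)$. The image of this ball in $H'$ is a connected subgraph with at most $C$ edges, all in $E_0$, so Lemma \ref{basic}(b) applies to it. Each edge belongs to at most $|B(R+1)|$ such balls, and each $x$ is the tail of at most $d$ elements of $\cO$. The right side of \eqref{summed} is therefore at most $C\sum_{e\in E_0}P'[D(e)]$.

On $D(e)$, the edge $e$ joins the cluster of $v$ to the cluster of $g$, so it is pivotal for $A$. Moreover $\sum_xf(x)\ge\mathbb{E}'[|\cC|\one_{A^c}]$, because $x\in K_x$. Hence
\[
\mathbb{E}'\big[|\cC|\one_{A^c}\big]\le C\sum_{e\in E_0}P'[e\text{ is pivotal for }A],
\]
and \eqref{density} gives $\chi\le CI$.

\smallskip
\textbf{Step 2:} $I\le C(\chi^{2/3}+1)$. Explore $H$ under $P_s$, starting from the vertices of $K$. At each step reveal a new edge incident to a vertex already found, and stop when $g$ is found or no such edge remains. This exploration decides $A$. On $A^c$ it reveals at most $(d+1)|\cC|$ edges. By Lemma \ref{pivotal}(b) and Jensen's inequality,
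\[
I\le C\big(\mathbb{E}_s\big[|\cC|^{2/3}\one_{A^c}\big]+1\big)\le C(\chi^{2/3}+1).
\]

The two steps give $\chi\le C(\chi^{2/3}+1)$. Since $\chi\le|\Lambda|$ is finite, it is bounded by a constant $C_2$.
\end{proof}

\subsection{Proving SQ4}

Let $N_2=\lceil C_2/\delta\rceil$ and assume that $\psi(p,N_2)\ge1-\delta$. We claim that for every $s\in[0,1]$,
\begin{equation}\label{gap}
u(s)\le3\delta\quad\Longrightarrow\quad u(s)\le2\delta .
\end{equation}
Let $K=K_z\subset\Lambda$ and let $\cC$ be as in Proposition \ref{volume}. Consider a configuration on $G$ in which $K$ meets a cluster with at least $N_2$ vertices. That cluster either leaves $\Lambda$ or is contained in it. So the restriction of the configuration to $E_0$ satisfies the increasing event $\{K\lr g\}\cup\{|\cC|\ge N_2\}$. By (P3), the law of the edges of $E_0$ under $P_s$ dominates their law under $\phi_p$. Consequently
\[
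P_s[K\nlr g,\ |\cC|<N_2]\le1-\psi(p,N_2)\le\delta .
\]
If $u(s)\le3\delta$, then Proposition \ref{volume} and Markov's inequality give
\[
P_s[K\nlr g,\ |\cC|\ge N_2]\le C_2/N_2\le\delta .
\]
Adding the two bounds and maximizing over $z$ proves \eqref{gap}.

The function $u$ is continuous, vanishes at $s=1$ and takes no value in $(2\delta,3\delta]$. Hence $u(0)\le2\delta$, and in particular $P_0[K_o\lr g]\ge1-2\delta$. Let $m$ be the number of edges of $K_o$. Opening these edges, we get from \eqref{insert} and \eqref{ends} that
\[
w_L(G,p)\ge(\epsilon/2)^m(1-2\delta).
\]
This holds for all $L>R$, so $\theta^1(G,p)>0$. This proves \textbf{SQ4} and completes the proof of Theorem \ref{criterion}. \qed

\section{Proof of Corollaries}

\subsection{Proof of Corollary \ref{critical}}

We use two known facts. First, by the theorems of Gromov and Trofimov \cite[Theorem 5.11]{Woe}, a transitive graph either has $|B(r)|$ of order $r^k$ for an integer $k$, or has $|B(r)|/r^k\to\infty$ for all $k$. Under our assumption there is therefore $c(G)>0$ with $|B(r)|\ge c(G)r^3$ for all $r$. Second, Bernoulli percolation has critical value less than $1$ on every transitive graph of superlinear growth \cite{DGRSY}. As $\phi_p$ dominates Bernoulli percolation of parameter $p/(p+q(1-p))$, we have $p_c:=p_c(G)\in(0,1)$. Fix $\epsilon$ with $\epsilon<p_c<1-2\epsilon$.

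By \eqref{freewired} it is enough to show that $\theta^0(G,p_c)=0$. Suppose not. By tail triviality we can choose $R$ such that $B(R)$ meets an infinite cluster with $\phi_{p_c}$-probability greater than $1-\delta$. For any $N$, condition \eqref{localcondition} then holds at $p_c$ for some $L$. Its left side is continuous in $p$, so
\begin{equation}\label{below}
\text{for every $N$ there is $p\in(\epsilon,p_c)$ with $\psi(p,N)\ge1-\delta$.}
\end{equation}

If $G$ is nonunimodular, take $N=N_2$. Then \textbf{SQ4} gives $\theta^1(G,p)>0$ for some $p<p_c$, which is impossible.

If $G$ is unimodular, apply Lemma \ref{second} with $r=\lceil n^{2/5}\rceil$, and use Lemma \ref{twoclusters}(a). We have $n/|B(r)|\le n^{-1/5}/c(G)$ and $r^{13/12}\Delta_n(p)\le Cn^{-1/15}$. So there is $C_3=C_3(q,G,R,\epsilon)$ such that, for all $p\in(\epsilon,p_c)$ and all $n$,
\[
\psi(p,n)\ge1-2\delta\quad\Longrightarrow\quad\psi(p,2n)\ge\psi(p,n)-C_3n^{-1/30}.
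\]
Choose $N$ with $C_3\sum_{j\ge0}(2^jN)^{-1/30}\le\delta$, and take $p$ from \eqref{below}. By induction, $\psi(p,2^jN)\ge1-2\delta$ for all $j$. Hence $\theta^0(G,p)>0$, which again contradicts $p<p_c$. \qed

\subsection{Proof of Corollary \ref{girth}}

The graphs $G_n$ converge locally to the $d$-regular tree. On a finite tree, $k(\omega)$ is the number of vertices minus the number of open edges. So the free measure on the $d$-regular tree is Bernoulli percolation of parameter $p/(p+q(1-p))$. This parameter equals the Bernoulli threshold $1/(d-1)$ exactly when $p=q/(d+q-2)$. Apply Theorem \ref{locality}. \qed

\appendix

\section{Pivotal Edges in the Random-Cluster Model}\label{appendix}

We prove here the bounds on pivotal edges used in Sections \ref{SQ3} and \ref{SQ4}. Part (a) below is a standard form of Russo's formula. For product measures, the first bound in (b) is due to O'Donnell and Servedio \cite{OS}.

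An \emph{exploration} reveals distinct edges $e_1,e_2,\dots,e_\tau$. The choice of the next edge, and the decision to stop, depend only on the states already revealed. The exploration \emph{decides} an event $A$ if, when it stops, these states determine whether $A$ occurs.

\begin{lemma}\label{pivotal}
Let $P$ be a random-cluster measure on a finite graph, with expectation $\mathbb{E}$. Let $E_0$ be a set of edges with a common parameter $p\in(0,1)$. Let $A$ be an increasing event and $I=\sum_{e\in E_0}P[e\text{ is pivotal for }A]$.
\begin{enumerate}
\item[(a)] We have $\frac{d}{dp}P[A]\ge I/2$.
\item[(b)] There is an absolute constant $c_0$ such that, for every exploration that decides $A$,
\[
\frac{p(1-p)}2\,I\le\min\Big\{\sqrt{\mathbb{E}[\tau]},\ \mathbb{E}\big[\tau^{2/3}\one_{A^c}\big]+c_0\Big\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r_e$ be as in (P1). Conditioning on all edges other than $e$ shows that $\omega_e-r_e$ has mean zero and that
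\[
\mathbb{E}[\one_A(\omega_e-r_e)]=\mathbb{E}\big[r_e(1-r_e)\one_{e\text{ is pivotal for }A}\big].
\]
By (P1) and (P2), $\Cov(\one_A,r_e)\ge0$. For $e\in E_0$ we also have $r_e(1-r_e)\ge p(1-p)/2$. Hence, for every edge $e$,
\begin{equation}\label{cov}
\Cov(\one_A,\omega_e)\ge\frac{p(1-p)}2\,\one_{e\in E_0}\,P[e\text{ is pivotal for }A].
\end{equation}
Part (a) follows from the identity $p(1-p)\frac{d}{dp}P[A]=\sum_{e\in E_0}\Cov(\one_A,\omega_e)$.

For (b), let $\mathcal{F}_i$ be generated by the first $i$ steps of the exploration, and set
\[
S_k:=\sum_{i=1}^{k\wedge\tau}\big(\omega_{e_i}-\mathbb{E}[\omega_{e_i}\mid\mathcal{F}_{i-1}]\big).
\]
This is a martingale of mean zero with increments bounded by $1$. By (P3), the conditional law given $\mathcal{F}_{i-1}$ is a random-cluster measure, so it satisfies \eqref{cov} for every unrevealed edge. Therefore
\begin{align*}
\mathbb{E}[S_\tau\one_A]&=\sum_{i\ge1}\mathbb{E}\big[\one_{\tau\ge i}\Cov(\one_A,\omega_{e_i}\mid\mathcal{F}_{i-1})\big]\\
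&\ge\frac{p(1-p)}2\sum_{i\ge1}P[\tau\ge i,\ e_i\in E_0,\ e_i\text{ is pivotal for }A].
\end{align*}
An exploration that decides $A$ reveals every pivotal edge, so the last sum equals $I$. Since $\mathbb{E}[S_\tau]=0$, we conclude that
\[
\frac{p(1-p)}2\,I\le\mathbb{E}\big[|S_\tau|\one_{A^c}\big].
\]
The first bound in (b) now follows from $\mathbb{E}[S_\tau^2]\le\mathbb{E}[\tau]$. For the second, note that on $\{\tau=k\}$ we have $|S_\tau|\le k^{2/3}+k\one_{|S_k|>k^{2/3}}$. Azuma's inequality gives $P[|S_k|>k^{2/3}]\le2\exp(-k^{1/3}/2)$. So we may take $c_0=\sum_{k\ge1}2k\exp(-k^{1/3}/2)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKN} M. Aizenman, H. Kesten and C. M. Newman. Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. \emph{Comm. Math. Phys.} 111 (1987), 505--531.

\bibitem{BNP} I. Benjamini, A. Nachmias and Y. Peres. Is the critical percolation probability local? \emph{Probab. Theory Related Fields} 149 (2011), 261--269.

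\bibitem{Bod} T. Bodineau. Slab percolation for the Ising model. \emph{Probab. Theory Related Fields} 132 (2005), 83--118.

\bibitem{CPZ} Z. Cai, E. B. Procaccia and Y. Zhang. Continuity and uniqueness of percolation critical parameters in Finitary Random Interlacements. arXiv:2109.11756, 2021.

\bibitem{CMT} D. Contreras, S. Martineau and V. Tassion. Locality of percolation for graphs with polynomial growth. arXiv:2205.10253, 2022.

\bibitem{DGRSY} H. Duminil-Copin, S. Goswami, A. Raoufi, F. Severo and A. Yadin. Existence of phase transition for percolation using the Gaussian free field. \emph{Duke Math. J.} 169 (2020), 3539--3563.

\bibitem{DGRS} H. Duminil-Copin, S. Goswami, P.-F. Rodriguez and F. Severo. Equality of critical parameters for percolation of Gaussian free field level sets. \emph{Duke Math. J.} 172 (2023), 839--913.

\bibitem{DRT} H. Duminil-Copin, A. Raoufi and V. Tassion. Sharp phase transition for the random-cluster and Potts models via decision trees. \emph{Ann. of Math.} 189 (2019), 75--99.

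\bibitem{DT} H. Duminil-Copin and V. Tassion. A note on Schramm's locality conjecture for random-cluster models. arXiv:1707.07626, 2017.

\bibitem{EH} P. Easo and T. Hutchcroft. The critical percolation probability is local. arXiv:2310.10983, 2023.

\bibitem{FK} C. M. Fortuin and P. W. Kasteleyn. On the random-cluster model I. Introduction and relation to other models. \emph{Physica} 57 (1972), 536--564.

\bibitem{Gri} G. Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.

\bibitem{Hag} O. H\"aggstr\"om. The random-cluster model on a homogeneous tree. \emph{Probab. Theory Related Fields} 104 (1996), 231--253.

\bibitem{HJL} O. H\"aggstr\"om, J. Jonasson and R. Lyons. Explicit isoperimetric constants and phase transitions in the random-cluster model. \emph{Ann. Probab.} 30 (2002), 443--473.

\bibitem{HH} J. Hermon and T. Hutchcroft. Supercritical percolation on nonamenable graphs: isoperimetry, analyticity, and exponential decay of the cluster size distribution. \emph{Invent. Math.} 224 (2021), 445--486.

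\bibitem{Hut} T. Hutchcroft. Locality of the critical probability for transitive graphs of exponential growth. \emph{Ann. Probab.} 48 (2020), 1352--1371.

\bibitem{LP} R. Lyons and Y. Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem{MT} S. Martineau and V. Tassion. Locality of percolation for abelian Cayley graphs. \emph{Ann. Probab.} 45 (2017), 1247--1277.

\bibitem{OS} R. O'Donnell and R. A. Servedio. Learning monotone decision trees in polynomial time. \emph{SIAM J. Comput.} 37 (2007), 827--844.

\bibitem{OAI} OpenAI. No percolation at criticality on quasi-transitive graphs. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{TN} T. Tran and T. M. Nguyen. Locality of Bernoulli site percolation on transitive graphs. arXiv:2609.07026, 2026.

\bibitem{Woe} W. Woess. \emph{Random Walks on Infinite Graphs and Groups}. Cambridge University Press, 2000.

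\bibitem{WY} W. Wu and S. Yang. Continuity of the phase transition for the random-cluster model with $1<q<2$. arXiv:2612.37386, 2026.

\end{thebibliography}

\end{document}
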